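\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.6cm]{geometry}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
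\newcommand{\cMtil}{\widetilde{\mathcal{M}}}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf W$^*$-superrigidity for left-right wreath products\vspace{0.5ex}\\
without negative curvature}

\vspace{1ex}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $\Gamma$ be any finitely generated nonamenable icc group whose finite subgroups have bounded order, or any icc group with property (T). We prove that $G=(\Z/2\Z)^{(\Gamma)}\rtimes(\Gamma\times\Gamma)$ is W$^*$-superrigid, for isomorphisms and for virtual isomorphisms, and with arbitrary $2$-cocycle twists. Donvil and Vaes proved this for weakly amenable, biexact groups with amenable centralizers. More generally, for a large class of wreath products $G$, we list all bifinite bimodules between $L_\mu(G)$ and an arbitrary twisted group von Neumann algebra. We also determine exactly which torsion-free icc groups $\Gamma$ give a left-right wreath product that is W$^*$-superrigid in the strong sense.
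\end{abstract}

\section{Introduction and main results}

A countable group $G$ is \emph{W$^*$-superrigid} if no other group has the same von Neumann algebra $L(G)$. The first such groups were generalized wreath products, found by Ioana, Popa and Vaes \cite{IPV10}. Berbec and Vaes \cite{BV12} then considered the \emph{left-right wreath product}
$$G=(\Z/2\Z)^{(\Gamma)}\rtimes(\Gamma\times\Gamma)$$
of a nonamenable group $\Gamma$ with infinite conjugacy classes (icc). They proved its W$^*$-superrigidity when $\Gamma$ is, for instance, a hyperbolic group or a free product. They expected the same for most nonamenable icc groups, while pointing out that there are exceptions. Berbec \cite{Ber14} added weakly amenable groups with positive first $\ell^2$-Betti number.

Donvil and Vaes \cite[Theorem A]{DV24a} obtained a much stronger conclusion, in which both algebras may be twisted by a $2$-cocycle and isomorphisms may be replaced by bifinite bimodules. Their theorem applies to the class $\cC$ of nonamenable, weakly amenable, biexact groups $\Gamma$ in which nontrivial elements have amenable centralizer. It is the basis for the superrigid groups with infinite center of \cite{DV24b}. Twisted superrigidity has since been proven for property (T) wreath-like products and their direct products \cite{CFQOT25,CVN26}. For property (T) lattices, the preprint \cite{OAI26} describes the bifinite bimodules with all twisted icc group factors.

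For left-right wreath products, the proofs have remained tied to negative curvature of $\Gamma$, because they locate the base algebra by means of structure theorems for normalizers such as \cite{PV12}. We give a proof that uses no such theorem. Neither weak amenability nor biexactness is needed, and of the hypothesis on centralizers only the following remains.
\begin{equation}\label{eq.star}\tag{$*$}
\parbox{0.85\textwidth}{Either $\Gamma$ has property (T), or there is a bound on the order of those \emph{finite} subgroups of $\Gamma$ that have a nonamenable centralizer.}
\end{equation}
We denote by $u_g\in L_\mu(G)$ and $v_h\in L_\om(\Lambda)$ the canonical unitaries. As in \cite{DV24a}, a $2$-cocycle is \emph{of finite type} if it belongs to a finite dimensional projective representation.

\begin{letterthm}\label{thm.A}
Let $\Gamma$ be a nonamenable icc group satisfying \eqref{eq.star}. Assume that $\Gamma$ is finitely generated or, more generally, that some finite subset of $\Gamma$ has trivial centralizer. Put $G=(\Z/2\Z)^{(\Gamma)}\rtimes(\Gamma\times\Gamma)$. Let $\Lambda$ be any countable group, $\mu\in Z^2(G,\T)$ and $\om\in Z^2(\Lambda,\T)$.
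\begin{enumerate}
\item Every isomorphism $L_\om(\Lambda)\to L_\mu(G)$ is of the form $v_h\mapsto\chi(h)\,w^*u_{\delta(h)}w$ for a group isomorphism $\delta:\Lambda\to G$, a map $\chi:\Lambda\to\T$ and a unitary $w$. In particular, $\om$ is then cohomologous to $\mu\circ\delta$.
\item A nonzero bifinite $L_\mu(G)$-$L_\om(\Lambda)$-bimodule exists if and only if some finite index subgroup $\Lambda_0<\Lambda$ has a homomorphism $\delta:\Lambda_0\to G$ with finite kernel and finite index image for which $(\mu\circ\delta)\,\overline\om$ is of finite type.
\end{enumerate}
\end{letterthm}

The hypotheses hold for every nonamenable group in which nontrivial elements have amenable centralizer, so that Theorem \ref{thm.A} contains \cite[Theorem A]{DV24a}. They hold for all infinite icc groups with property (T). They also hold for \emph{all finitely generated, virtually torsion-free, nonamenable icc groups}. Thus, among finitely generated nonamenable icc groups, we cover the linear groups in characteristic zero, the mapping class groups and the right-angled Artin groups. In this generality, already the untwisted case of (i) is new.

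We deduce Theorem \ref{thm.A} from a classification of bimodules. Take $\delta:\Lambda_0\to G$ as in (ii) and a finite dimensional projective representation $\pi$ of $\Lambda_0$ with $2$-cocycle $(\mu\circ\delta)\,\overline\om$. Inducing $\pi$ from the graph of $\delta$ gives a $(\mu\times\overline\om)$-representation of $G\times\Lambda$. Written as $\xi\mapsto u_g\xi v_h^*$, it is a bifinite $L_\mu(G)$-$L_\om(\Lambda)$-bimodule, which we denote by $\cH(\delta,\pi)$. Bimodules of this kind also appear in \cite{DV24a,OAI26}.

\begin{letterthm}\label{thm.B}
Let a countable group $\cG$ act with infinite orbits on a nonempty countable set $I$. Assume that $\Stab i$ has infinite orbits on $I\setminus\{i\}$ for every $i\in I$, and that some finite set $F_0\subset I$ has trivial pointwise stabilizer. Assume moreover one of the following.
\begin{enumerate}[label=(\alph*)]
\item $\cG$ has property (T).
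\item $\cG$ has commuting subgroups $\cG_1,\cG_2$, neither of which preserves a mean on $I$, such that $\cG_1\cG_2$ is normal in $\cG$. There is a $\kappa\geq1$ such that the stabilizer of every finite set $F\subset I$ with $|F|\geq\kappa$ is amenable or has infinitely many finite orbits on $I$.
\end{enumerate}
Put $G=(\Z/2\Z)^{(I)}\rtimes\cG$. For every countable group $\Lambda$ and all $2$-cocycles $\mu$ and $\om$, every bifinite $L_\mu(G)$-$L_\om(\Lambda)$-bimodule is a finite direct sum of bimodules $\cH(\delta,\pi)$. Both conclusions of Theorem \ref{thm.A} hold for $G$.
\end{letterthm}

Besides left-right actions, Theorem \ref{thm.B} applies to $\operatorname{PSL}(n,\Z)\actson\mathbb{P}^{n-1}(\mathbb{Q})$ for $n\geq3$, and to the actions $\Gamma_0\wr\Z\actson(\Gamma_0\wr\Z)/\Z$ of \cite{IPV10}, with $\Gamma_0$ any nonamenable group.

Our last result shows that the hypotheses of Theorem \ref{thm.A} on an icc group, other than \eqref{eq.star}, are necessary. We call $G$ \emph{strongly W$^*$-superrigid} if it satisfies \cite[Definition A]{BV12}: an isomorphism $L(\Lambda)\to L(G)^t$ can only exist for $t=1$, and is then of the form in Theorem \ref{thm.A}(i).

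\begin{letterthm}\label{thm.C}
Let $\Gamma$ be an infinite icc group satisfying \eqref{eq.star}, for example a torsion-free one. Then $(\Z/2\Z)^{(\Gamma)}\rtimes(\Gamma\times\Gamma)$ is strongly W$^*$-superrigid if and only if $\Gamma$ is nonamenable and has a finite subset with trivial centralizer.
\end{letterthm}

The ``only if'' part does not use \eqref{eq.star}. We have not been able to decide whether \eqref{eq.star} can be removed altogether. It enters at a single place, the spectral gap argument for Theorem \ref{thm.tight}.

To outline the proof, let $\cH$ be a bifinite bimodule between $M=L_\mu(G)$ and $L_\om(\Lambda)$. The Hilbert-Schmidt operators $\HS(\cH)$ form an $M$-$M$-bimodule with a commuting action of $L(\Lambda)$. This is a form of the comultiplication of \cite{Ioa10,IPV10} in which source and target play symmetric roles. In Section \ref{sec.coeff}, we show that it preserves $L_\mu(\cG)$. We use Popa's spectral gap principle \cite{Pop06} and, as in \cite[Theorem 3.1]{BV12}, discard short tensors. The obstacle is that the stabilizers of long tensors may be nonamenable. However, they centralize infinite subgroups of the base. We prove that such subgroups are never rigid. By symmetry, this reduces the required spectral gap to that of the given action $\cG_1\actson I$.

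We never locate the base algebra, and we do not use the height arguments of \cite{IPV10,DV24a}. Instead, we show in Section \ref{sec.algebra} that the part of $\HS(\cH)$ corresponding to $L_\mu(\cG)$ is an algebra. The translates of its minimal central projections form a magic unitary, in the language of quantum permutation groups \cite{Wan98}, between a $\Lambda$-set and the infinite hypercube $(\Z/2\Z)^{(I)}$. In Section \ref{sec.cube}, we prove that its entries commute. They then cut $\cH$ into finite dimensional subspaces that are permuted by $G\times\Lambda$.

\section{Preliminaries}

\subsection{Modules and traces}

A bimodule is \emph{bifinite} if it is finitely generated on both sides. Given a left or right Hilbert module over a tracial von Neumann algebra $R$, we denote by $\Tr_R$ the canonical semifinite trace on the commutant of $R$, so that $\Tr_R(1)$ is the dimension. Let $R=Q\ovt L_\mu(K)$ and $R_0=Q\ovt L_\mu(K_0)$ for a subgroup $K_0<K$. If $X\geq0$ commutes with $R_0$ and the sum below is bounded, then
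\begin{equation}\label{eq.ind}
\Tr_{R_0}(X)=\Tr_R\Bigl(\sum_{g\in K/K_0}u_gXu_g^*\Bigr),
\end{equation}
and similarly for right modules. This holds because coset representatives form an orthonormal basis of $R$ over $R_0$. In particular, having finite trace passes to finite index subgroups.

We use the following part of Popa's intertwining theorem \cite[Theorem 2.1]{Pop03}. Let $\cM$ be tracial, with von Neumann subalgebras $A\subset p\cM p$ and $B\subset\cM$. If $pL^2(\cM)$ has a nonzero $A$-$B$-subbimodule of finite $B$-dimension, there are a nonzero partial isometry $v\in M_{1,n}(\C)\ot p\cM$ and a $*$-homomorphism $\theta:A\to M_n(\C)\ot B$ with $av=v\theta(a)$ for all $a\in A$.

An $A$-$B$-bimodule is \emph{coarse} if $A\ovt B\op$ acts normally on it. When $A$ is diffuse, a coarse bimodule has no nonzero subbimodule of finite $B$-dimension.

The next lemma is a version of the usual weak mixing argument. We apply it many times.

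\begin{lemma}\label{lem.mass}
Let $R$ be a tracial von Neumann algebra acting on a Hilbert space, and $\pi$ a projective representation of a group $K$ in $R'$. Let $K$ act on a countable set $\Omega$. Assume that $(Z_s)_{s\in\Omega}$ are positive elements of $R'$ with bounded sum and $\pi(g)Z_s\pi(g)^*=Z_{g\cdot s}$. If $X\in R'$ is positive, commutes with $\pi(K)$ and has $\Tr_R(X)<\infty$, then $XZ_s=0$ for every $s$ with an infinite orbit.
\end{lemma}
\begin{proof}
The function $s\mapsto\Tr_R(X^{1/2}Z_sX^{1/2})$ is nonnegative, summable and $K$-invariant.
\end{proof}

\subsection{Wreath products and the length deformation}\label{sec.length}

Until the end of Section \ref{sec.cube}, we fix $\cG\actson I$, a nonempty $F_0$ and $\mu$ as in Theorem \ref{thm.B}. We view $\Sigma=(\Z/2\Z)^{(I)}$ as the group of finite subsets of $I$ under symmetric difference, and write
$$G=\Sigma\rtimes\cG\;,\qquad M=L_\mu(G)\;,\qquad S=L_\mu(\cG)\;.$$
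We let $G$ act on $I$ through $\cG$. For $F\in\Sigma$, the group $\Stab F<\cG$ is the setwise stabilizer. It is finite if $F$ contains a translate of $F_0$. Since all orbits in $I$ are infinite, every finite set has arbitrarily many disjoint translates. So every nonempty $F\in\Sigma$ has an infinite $\cG$-orbit. Each element outside $\Sigma$ has a nontrivial commutator with some $\{i\}$, and it follows that $G$ is icc.

Identifying $\Sigma$ with $G/\cG$ and with $\cG\backslash G$, we get a left and a right action of $G$:
$$(F'k)\cdot F=F'\sd kF\;,\qquad F\cdot(kF')=k^{-1}F\sd F'\qquad(k\in\cG,\ F,F'\in\Sigma).$$
Both extend continuously to the compact space $\{0,1\}^I$.

Put $|Fk|=|kF|=|F|$. Let $Q$ be a tracial von Neumann algebra and $\cM=Q\ovt M$. We expand $x\in\cM$ as $x=\sum_gx_g\ot u_g$ and denote by $\Pi_L$ the orthogonal projection of $L^2(\cM)$ onto the part where $|g|\leq L$. A bounded subset of $\cM$ is called \emph{tight} if $\|x-\Pi_L(x)\|_2\to0$ uniformly on it as $L\to\infty$.

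Tightness is detected by a Gaussian version, as in \cite{Sin10}, of Popa's malleable deformation \cite{Pop03}. Equip $\R^I$ with the product of standard Gaussian measures. Let $\cG$ permute the coordinates $s_i$ and let $F\in\Sigma$ change the signs of those in $F$. Put $\cMtil=Q\ovt(L^\infty(\R^I)\rtimes_\mu G)$. The formula
$$\al_t(u_{Fk})=\exp\Bigl(\mathrm{i}t\sum_{i\in F}s_i\Bigr)\,u_{Fk}$$
defines trace preserving automorphisms of $\cMtil$ that fix $Q\ovt L^\infty(\R^I)$. For $x\in\cM$, we have
$$\|\al_t(x)-x\|_2^2=2\sum_g\bigl(1-e^{-t^2|g|/2}\bigr)\|x_g\|_2^2\;.$$
So a bounded set is tight if and only if $\al_t\to\mathrm{id}$ uniformly on it in $\|\cdot\|_2$ as $t\to0$. In particular, the product of two tight sets is tight.

\section{Bifinite bimodules with coefficients}\label{sec.coeff}

\begin{definition}
Let $Q$ be a tracial von Neumann algebra. An $M$-$M$-bimodule $\cK$ with a commuting right $Q$-action is \emph{$Q$-bifinite} if these actions turn $\cK$ into a finitely generated right $(Q\ovt M)$-module and into a finitely generated left $(M\ovt Q\op)$-module.
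\end{definition}

The definition is symmetric: the conjugate $\overline\cK$ is $Q\op$-bifinite. Fix a $Q$-bifinite $\cK$, and denote by $R_g$ right multiplication by $u_g$. The goal of this section is to construct certain operators that commute with $Q$. So we may replace $\cK$ by $\cK^{\oplus n}$ and $Q$ by $M_n(\C)\ot Q$, and assume that $\cK=pL^2(\cM)$ with $\cM=Q\ovt M$. Then $u_g$ acts on the left by a unitary $\psi(g)\in p\cM p$.

\subsection{Tight subgroups and resolutions}

Let $K<G$ be a subgroup. The elements $x\in p\cM p$ for which $\psi(K)x$ is tight form a right ideal that is closed in $\|\cdot\|_2$. It thus equals $q(K)\,p\cM p$ for a projection $q(K)$. Every unitary of $p\cM p$ that normalizes $\T\psi(K)$ preserves this ideal under left multiplication, and hence commutes with $q(K)$. Also, $q(gKg^{-1})=\psi(g)q(K)\psi(g)^*$.

\begin{definition}
Let $q\in p\cM p$ be a projection commuting with $\psi(K)$. A \emph{$K$-invariant resolution} of $q$ is a family $(Z_F)_{F\in\Sigma}$ of positive operators on $\cK$ that commute with $\psi(K)$ and with the right $Q$-action, and satisfy
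$$\sum_{F\in\Sigma}Z_F=q\qquad\text{and}\qquad R_gZ_FR_g^*=Z_{F\cdot g}\quad\text{for all } g\in G,\ F\in\Sigma.$$
\end{definition}

Arguments based on malleability usually require a mixing assumption. We avoid it with the Baire category argument behind the fixed point theorem of Namioka and Phelps \cite{NP75}.

\begin{lemma}\label{lem.baire}
Let $K<G$ and let $q\in p\cM p$ be a nonzero projection commuting with $\psi(K)$.
\begin{enumerate}
\item If $\inf_{g\in K}\|\Pi_L(\psi(g)q)\|_2>0$ for some $L$, a nonzero subprojection of $q$ has a $K$-invariant resolution.
\item If $\psi(K)q$ is tight, then $q$ has a $K$-invariant resolution.
\item If $q$ has a $K$-invariant resolution, then $q\cK$ contains a nonzero $\psi(K)$-invariant right $(Q\ovt S)$-submodule of finite dimension, and $q(K)\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Consider the positive operator valued measures $\Phi$ on $\{0,1\}^I$, with values in $B(q\cK)$ and total mass $1$, that commute with the right $Q$-action and satisfy $R_g\Phi(U)R_g^*=\Phi(U\cdot g)$. They form a compact space for pointwise weak convergence on $C(\{0,1\}^I)$. The group $K$ acts on it by the homeomorphisms $\Phi\mapsto\psi(g)^*\Phi\,\psi(g)$. For closed $U$, the function $\Phi\mapsto\langle\Phi(U)q,q\rangle$ is upper semicontinuous.

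Compressing the decomposition $L^2(\cM)=\bigoplus_FL^2(Q\ovt S)u_F$ to $q\cK$ gives one such measure $\Phi_0$. The set $U_L=\{F:|F|\leq L\}$ is closed and countable, and
$$\langle\psi(g)^*\Phi_0(U_L)\psi(g)q,q\rangle=\|\Pi_L(\psi(g)q)\|_2^2\;.$$
Let $\cY$ be a minimal nonempty closed invariant subset of the orbit closure of $\Phi_0$. By semicontinuity, $\langle\Phi(U_L)q,q\rangle>0$ for all $\Phi\in\cY$. So $\cY$ is covered by the countably many closed sets $\{\Phi:\langle\Phi(\{F\})q,q\rangle\geq1/m\}$. One of them has nonempty interior in $\cY$. By minimality, its translates under a finite set $E\subset K$ cover $\cY$. Fix $\Phi\in\cY$ and put $T=\Phi(\{\emptyset\})$. With $\xi_s=\psi(s)qu_F^*$, we obtain
$$\sum_{s\in E}\langle\psi(g)^*T\psi(g)\xi_s,\xi_s\rangle\geq1/m\quad\text{for all } g\in K.$$

The operator $T$ commutes with the right action of $Q\ovt S$ and satisfies $\sum_{F'}R_{F'}TR_{F'}^*\leq q$. By \eqref{eq.ind}, $\Tr_{Q\ovt S}(T)<\infty$. Let $T_0$ be the element of minimal $2$-norm in the weakly closed convex hull of the operators $\psi(g)^*T\psi(g)$. It commutes with $\psi(K)$ and is nonzero by the displayed inequality. The sum $a=\sum_{F'}R_{F'}T_0R_{F'}^*\leq q$ commutes with the right $\cM$-action. So $a$ is a nonzero element of $q\cM q$ commuting with $\psi(K)$. Take a nonzero spectral projection $q_0=1_{[\eps,1]}(a)$ and put $b=a^{-1/2}q_0$. The operators $R_{F'}bT_0bR_{F'}^*$ form a $K$-invariant resolution of $q_0$.

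(ii) Point (i) applies to all nonzero subprojections of $q$ that commute with $\psi(K)$. We conclude by a maximality argument.

(iii) By \eqref{eq.ind}, $\Tr_{Q\ovt S}(Z_\emptyset)<\infty$. A nonzero spectral subspace of $Z_\emptyset$ away from $0$ is the required submodule. Popa's theorem gives $v\neq0$ with $\psi(g)vv^*=v\theta(g)v^*$, where the $\theta(g)$ are contractive matrices over $Q\ovt S$. So $\psi(K)vv^*$ is tight.
\end{proof}

\subsection{Infinite subgroups of the base}

In the following proposition, we use that $\cK$ is finitely generated on both sides.

\begin{proposition}\label{prop.long}
Every infinite subgroup $\Sigma_0<\Sigma$ contains a sequence $\sigma_n$ such that $\|\Pi_L(\psi(\sigma_n))\|_2\to0$ for all $L$.
\end{proposition}
\begin{proof}
Assume the contrary. By Lemma \ref{lem.baire}(i) and (iii), $q(\Sigma_0)\neq0$. By (ii) and (iii), there is a nonzero $\psi(\Sigma_0)$-invariant $(Q\ovt S)$-submodule $X\subset q(\Sigma_0)\cK$ of finite dimension. For $g\in G$, put
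$$\Sigma_g=g\Sigma_0g^{-1}\;,\qquad q_g=q(\Sigma_g)\;,\qquad X_g=\psi(g)X\subset q_g\cK\;.$$
Since $\Sigma$ is abelian, $q_g$ commutes with $\psi(\Sigma)$. Then the unitary $2q_{g'}-p$ commutes with $\psi(\Sigma_g)$, and hence with $q_g$. So the projections $q_g$ commute among each other.

Fix a finite set $E\subset G$. For each atom $r$ of the algebra generated by $p$ and $(q_g)_{g\in E}$, let $K_r$ be the product of the groups $\Sigma_g$ with $g\in E$ and $r\leq q_g$. Then $\psi(K_r)r$ is tight, so that $r$ has a $K_r$-invariant resolution $(Z_F^r)$. Put $Z_F=\sum_rZ^r_F$ and note that $\sum_FZ_F=1$.

We claim that $Z_FX_g=0$ whenever $g\in E$ and $\Stab F$ is finite. If $rq_g=0$, clearly $Z_F^rX_g=0$. If $r\leq q_g$, define
$$V:\cK\to\cK\ot L^2(S):V\xi=\sum_{k\in\cG}(Z^r_F)^{1/2}(\xi u_k^*)\ot u_k\;.$$
We have $\|V\xi\|^2=\sum_k\langle Z^r_{F\cdot k}\xi,\xi\rangle\leq|\Stab F|\,\|\xi\|^2$. On the target, let $L_\mu(\Sigma_g)$ and $Q$ act on the first tensor factor, and let $S$ act on the right of the second. Then $V$ is an $L_\mu(\Sigma_g)$-$(Q\ovt S)$-bimodular map into a coarse bimodule. Since $L_\mu(\Sigma_g)$ is diffuse and $X_g$ has finite dimension, $VX_g=0$. This proves the claim.

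Let $f_E$ be the projection onto the closed span of the $X_g$, $g\in E$. By the claim, $f_E$ is dominated by the sum of the $Z_F$ over the sets $F$ that contain no translate of $F_0$. Let $U$ be a union of $n$ disjoint translates of $F_0$. If $F$ is fixed and $F'\subset U$ is uniformly random, the probability that $F\sd F'$ contains none of these $n$ translates is $(1-2^{-|F_0|})^n$. Therefore,
$$2^{-|U|}\sum_{F'\subset U}R_{F'}f_ER_{F'}^*\leq(1-2^{-|F_0|})^n\;.$$
As $E$ increases to $G$, the same inequality follows for $f=\sup_Ef_E$. Both $f$ and the $R_{F'}$ commute with $M\ovt Q\op$. Applying the finite trace $\Tr_{M\ovt Q\op}$ and letting $n\to\infty$, we find that $f=0$. This contradicts $X\neq0$.
\end{proof}

The asymptotically equivariant measures in the next proof are a simple form of those used by Ozawa to prove biexactness of wreath products, see \cite[Section 15.3]{BO08}.

\begin{lemma}\label{lem.ucp}
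Assume that $\cG_0<\cG$ is amenable or has infinitely many finite orbits on $I$. Put $C=\Sigma\rtimes\cG_0$. There is a unital positive map $\Phi:\ell^\infty(I)\to B(\cK)$ whose range commutes with the right action of $Q\ovt L_\mu(C)$ and such that $\psi(g)\Phi(f)\psi(g)^*=\Phi(g\cdot f)$ for all $g\in G$.
\end{lemma}
\begin{proof}
Passing to $\overline\cK$, it suffices to prove the mirror image of this statement. So we construct $\Phi$ commuting with $\psi(C)$ and the right $Q$-action, and satisfying $R_g^*\Phi(f)R_g=\Phi(g\cdot f)$. Given probability measures $(m_g)_{g\in G}$ on $I$, let $D(f)$ be the operator on $L^2(\cM)$ that multiplies $L^2(Q)\ot u_g$ by $\int f\,dm_g$.

First assume that $\cG_0$, and hence $C$, is amenable. Fix $i_0\in I$ and let $m_g$ be the point mass at $g^{-1}i_0$. Then $R_g^*D(f)R_g=D(g\cdot f)$. We define $\Phi(f)$ by averaging $\psi(c)^*D(f)\psi(c)$ with an invariant mean on $C$.

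In the other case, the $\cG_0$-invariant finite sets form an infinite subgroup $\Sigma_0<\Sigma$ that is central in $C$. Take $\sigma_n\in\Sigma_0$ as in Proposition \ref{prop.long} and put $w_n=\psi(\sigma_n)$. For $g=kF$ with $F\neq\emptyset$, let $m_g$ be the uniform measure on $F$. Choose $m_g$ arbitrarily when $|g|=0$. For fixed $s,t\in G$,
\begin{equation}\label{eq.array}
\|m_{sgt}-t^{-1}\cdot m_g\|_1\to0\quad\text{as } |g|\to\infty.
\end{equation}
Define $\Phi(f)$ as the weak limit of $w_n^*D(f)w_n$ along a free ultrafilter. It commutes with the right $Q$-action. Let $y,y'\in\cM$ have finite Fourier support. Since $\|\Pi_L(w_ny)\|_2\to0$ for all $L$, we get from \eqref{eq.array} that $R_g^*\Phi(f)R_g=\Phi(g\cdot f)$. We also get that
\begin{equation}\label{eq.comm}
\langle D(f)xw_ny,w_ny'\rangle-\langle D(f)w_ny,x^*w_ny'\rangle\to0
\end{equation}
for every $x$ with finite Fourier support. Both terms are bounded by $\|f\|_\infty\|x\|_2\|y\|\,\|y'\|$, so that \eqref{eq.comm} holds for all $x\in\cM$. For $x=\psi(c)$ with $c\in C$, we have $xw_n=\eps_nw_nx$ with $\eps_n\in\T$. After division by $\eps_n$, \eqref{eq.comm} says that $\Phi(f)$ commutes with $\psi(c)$.
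\end{proof}

\subsection{Spectral gap}

\begin{theorem}\label{thm.tight}
The identity operator of every $Q$-bifinite bimodule has a $\cG$-invariant resolution.
\end{theorem}
\begin{proof}
By Lemma \ref{lem.baire}(ii), it suffices to prove that $\psi(\cG)$ is tight.

In case (a), consider the unitary representations $\xi\mapsto\al_t(\psi(g))\xi\psi(g)^*$ of $\cG$ on $\al_t(p)L^2(\cMtil)p$. The vectors $\al_t(p)p$ are almost invariant as $t\to0$. By property (T), they are so uniformly in $g$. Hence $\al_t\to\mathrm{id}$ uniformly on $\psi(\cG)$.

In case (b), write $L^2(\cMtil)=L^2(\R^I)\ot L^2(\cM)$. The Hermite polynomials $H_\nu$, indexed by the finitely supported multi-indices $\nu$ on $I$, form an orthonormal basis of $L^2(\R^I)$ that $G$ permutes up to sign. Let $\cW$ be the $\cM$-$\cM$-subbimodule spanned by the $H_\nu\ot L^2(\cM)$ with $|\supp\nu|\geq\kappa$. Taking one $\nu$ in each $\cG$-orbit, we have
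$$p\cW=\bigoplus_\nu\cK\ot_{\cM_\nu}\bigl(H_\nu\ot L^2(\cM)\bigr)\;,\qquad\cM_\nu=Q\ovt L_\mu(\Sigma\rtimes\Stab\nu)\;.$$
Since $\Stab\nu$ has finite index in $\Stab(\supp\nu)$, Lemma \ref{lem.ucp} applies to it and gives a map $\Phi_\nu$. Then $\Phi=\bigoplus_\nu(\Phi_\nu\ot1)$ is a unital positive map $\ell^\infty(I)\to B(p\cW)$. Its range commutes with the right $\cM$-action, and $\psi(g)\Phi(f)\psi(g)^*=\Phi(g\cdot f)$.

{\bf Claim.} Let $K_1,K_2<\cG$. Assume that $K_1$ preserves no mean on $I$, and that for each $g\in K_1$, the set $\{\psi(h^{-1}gh):h\in K_2\}$ is tight. Then $\psi(K_2)$ is tight.

If not, take $\eps>0$ and $h_n\in K_2$ with $\|(1-\Pi_n)\psi(h_n)\|_2\geq\eps$. Put $t_n=n^{-1/3}$ and $\zeta_n=p\,P_\cW(\al_{t_n}(\psi(h_n)))\,p$. For all $x\in\cM$,
$$\|P_\cW(\al_t(x))\|_2^2=\sum_g\|x_g\|_2^2\;\operatorname{Prob}\bigl(\operatorname{Bin}(|g|,1-e^{-t^2})\geq\kappa\bigr)\;.$$
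Since $nt_n^2\to\infty$ and $\|\al_{t_n}(p)-p\|_2\to0$, we get $\liminf_n\|\zeta_n\|\geq\eps$. Fix $g\in K_1$ and put $g_n=h_n^{-1}gh_n$. Then $\psi(g)\psi(h_n)=c_n\psi(h_n)\psi(g_n)$ with $c_n\in\T$. Applying $\al_{t_n}$ and using the tightness assumption, we find that
$$\|\psi(g)\zeta_n-c_n\zeta_n\psi(g_n)\|\to0\;.$$
As $\Phi(f)$ commutes with right multiplication by $\psi(g_n)$, every limit point of the states $f\mapsto\|\zeta_n\|^{-2}\langle\Phi(f)\zeta_n,\zeta_n\rangle$ is a $K_1$-invariant mean on $I$. This contradiction proves the claim.

Applying the claim to $(\cG_1,\cG_2)$ and to $(\cG_2,\cG_1)$, we see that $\psi(\cG_1\cG_2)$ is tight. We then apply it to $(\cG_1\cG_2,\cG)$.
\end{proof}

\section{An invariant algebra of Hilbert-Schmidt operators}\label{sec.algebra}

In this section and the next, $N=L_\om(\Lambda)$ and $\cH$ is a nonzero bifinite $M$-$N$-bimodule. Write $\rho(x)\xi=\xi x$ and $\rho_h=\rho(v_h)$. The functional $\Tr_M\circ\rho$ is a finite normal trace on $N$. We assume that its density is bounded:
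\begin{equation}\label{eq.bound}
\Tr_M(\rho(x))\leq c_0\,\tau(x)\quad\text{for some } c_0>0 \text{ and all } x\in N^+.
\end{equation}
Cutting with central projections of $N$, every bifinite bimodule is a direct sum of such ones.

Put $\cK=\HS(\cH)=\cH\ot\overline\cH$. Composition of operators makes $\cK$ an $M$-$M$-bimodule, and $T\cdot h=\rho_hT\rho_h^*$ is a commuting right action of $\Lambda$.

\begin{lemma}
With $Q=L(\Lambda)$, the bimodule $\cK$ is $Q$-bifinite.
\end{lemma}
\begin{proof}
The right $N$-module $\cH$ embeds in $L^2(N)^{\oplus n}$. The unitary
$$L^2(N)\ot\overline\cH\to\ell^2(\Lambda)\ot\overline\cH:v_h\ot\overline\eta\mapsto\delta_h\ot\overline{\eta v_h^*}$$
is right $M$-modular and turns the diagonal $\Lambda$-action into right translation on $\ell^2(\Lambda)$. So $\cK$ is a finitely generated right $(Q\ovt M)$-module. The antiunitary $J(T)=T^*$ commutes with $\Lambda$ and exchanges the two $M$-actions, which gives the other half.
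\end{proof}

\begin{proposition}\label{prop.K0}
There is a closed, $\Lambda$-invariant $S$-$S$-subbimodule $\cK_0\subset\cK$ with the following properties.
\begin{enumerate}
\item $\cK_0^*=\cK_0$ and $\cK=\bigoplus_{F\in\Sigma}\cK_0u_F=\bigoplus_{F\in\Sigma}u_F\cK_0$.
\item $\cK_0$ contains every closed, $\Lambda$-invariant $S$-$S$-subbimodule that has finite dimension as a left $(S\ovt Q\op)$-module.
\item $\cK_0$ is closed under composition of operators.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(Z_F)$ be given by Theorem \ref{thm.tight}. These operators commute with the left action of $S\ovt Q\op$ and are permuted by the right action of $\cG$. By Lemma \ref{lem.mass}, we have $XZ_F=0$ for $F\neq\emptyset$, that is, $X=XZ_\emptyset$, whenever $X\geq0$ commutes with both of these actions and has $\Tr_{S\ovt Q\op}(X)<\infty$.

By \eqref{eq.ind}, this applies to $X=JZ_\emptyset J$. Conjugating $X=XZ_\emptyset$ by $J$ gives $Z_\emptyset=Z_\emptyset X$. Taking adjoints, $Z_\emptyset=XZ_\emptyset=X$. So $Z_\emptyset$ is a projection commuting with $J$. Its range $\cK_0$ satisfies (i), and (ii) follows from the previous paragraph.

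To prove (iii), consider the $M$-$M$-bimodule $\cL=\cK\ot_M\cK$ with its commuting action of $\Lambda\times\Lambda$. As a left $(M\ovt Q\op)$-module, the second factor embeds in a finite multiple of $L^2(M)\ot L^2(Q)$. So $\cL$ is a finitely generated left $(M\ovt Q\op\ovt Q\op)$-module. By (i), we have $\cK=L^2(M)\ot_S\cK_0$, and thus
$$\cL=\cK\ot_S\cK_0=\bigoplus_{F\in\Sigma}u_F\cL_0\quad\text{where}\quad\cL_0=\cK_0\ot_S\cK_0\;.$$
By \eqref{eq.ind}, $\cL_0$ has finite dimension over $R=S\ovt Q\op\ovt Q\op$. It is also invariant under the right action of $\cG$.

Write $\cL=\cH\ot(\overline\cH\ot_M\cH)\ot\overline\cH$. The middle factor is $L^2(M',\Tr_M)$, where $M'$ is the commutant on $\cH$ and $\overline\eta\ot_M\xi$ corresponds to the element $\zeta$ with $\Tr_M(x\zeta)=\langle x\xi,\eta\rangle$ for $x\in M'$. By \eqref{eq.bound}, $\sum_h|\Tr_M(\rho_h\zeta)|^2\leq c_0\|\zeta\|_2^2$. We therefore have $M$-$M$-bimodular operators
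$$m_h:\cL\to\cK:m_h(T\ot_MT')=T\,\rho_hT'\rho_h^*\qquad\text{with}\quad\sum_{h\in\Lambda}m_h^*m_h\leq c_0\;.$$
Here $T'$ is a left $M$-bounded vector. For $s,t\in\Lambda$ and $\xi\in\cL$, we have $m_h(\xi\cdot(s,t))=m_{ths^{-1}}(\xi)\cdot s$. So the positive operators $B_F=\sum_hm_h^*Z_Fm_h$ commute with $R$. They have bounded sum and are permuted by the right action of $\cG$. By Lemma \ref{lem.mass}, $B_F\cL_0=0$ for $F\neq\emptyset$. In particular, $m_e(\cL_0)\subset\cK_0$. Since the bounded vectors are dense in $\cK_0$, this proves (iii).
\end{proof}

\begin{proposition}\label{prop.decomp}
There is an orthogonal decomposition $\cH=\bigoplus_{c\in\cX}\cH_c$ into nonzero $S$-submodules that are permuted by $\Lambda$, such that $\cH=\bigoplus_{F\in\Sigma}u_F\cH_c$ for every $c\in\cX$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop.K0}, $\cK_0$ is a nondegenerate $*$-algebra of compact operators. So $\cA=\cK_0''$ is a direct sum of type I factors, each acting with finite multiplicity. Being a closed and weakly dense $\cA$-$\cA$-subbimodule of $\cA\cap\HS(\cH)$, the space $\cK_0$ equals $\cA\cap\HS(\cH)$. Let $(e_c)_{c\in\cX}$ be the minimal central projections of $\cA$ and put $\cH_c=e_c\cH$. Since $S\cK_0\subset\cK_0$, we have $S\subset\cA$, so that each $\cH_c$ is an $S$-module. The unitaries $\rho_h$ normalize $\cA$ and thus permute the $\cH_c$.

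Let $\Lambda_c$ be the stabilizer of $c$. We have $\HS(\cH_c)=e_c\cK_0\ot\cA'e_c$, where $S$ acts on the first factor, $\Lambda_c$ acts diagonally and $\cA'e_c$ is finite dimensional. By \eqref{eq.ind}, $e_c\cK_0$ has finite dimension over $S\ovt L(\Lambda_c)\op$. Tensoring with a finite dimensional representation preserves this property. Again by \eqref{eq.ind}, the sum of the spaces $\HS(\cH_{c'})$ over the orbit of $c$ has finite dimension over $S\ovt Q\op$. By Proposition \ref{prop.K0}(ii), it is contained in $\cK_0$. Hence $\cK_0=\bigoplus_c\HS(\cH_c)$.

Multiplying $\cK=\bigoplus_Fu_F\cK_0$ on the right by $e_c$ now gives $\cH\ot\overline{\cH_c}=\bigoplus_Fu_F\cH_c\ot\overline{\cH_c}$.
\end{proof}

\section{Commutativity of the magic unitary}\label{sec.cube}

We keep the notation of Proposition \ref{prop.decomp} and put $e(c,F)=u_Fe_cu_F^*$. We abbreviate $\{i\}$ to $i$. These projections satisfy
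\begin{equation}\label{eq.magic}
\sum_{c\in\cX}e(c,F)=1=\sum_{F\in\Sigma}e(c,F)\;,
\end{equation}
as well as $u_ge(c,F)u_g^*=e(c,g\cdot F)$ and $\rho_he(c,F)\rho_h^*=e(c\cdot h,F)$. We call $c,d\in\cX$ \emph{adjacent} if $e_c\,e(d,i)\neq0$ for some $i\in I$. This relation is symmetric, as one sees by conjugating with $u_{\{i\}}$, and it implies $c\neq d$.

\begin{lemma}\label{lem.edge}
The projections $e(c,F)$ and $e(d,F')$ commute whenever $|F\sd F'|=1$. If $c$ and $d$ are adjacent and $|F\sd F'|\neq1$, they are orthogonal.
\end{lemma}
\begin{proof}
Conjugating by $u_F$, we only have to compare $e_c$ with the other projections. Fix $c$, put $X(d,F)=e_c\,e(d,F)\,e_c$ and write $\Lambda_{c,d}=\Lambda_c\cap\Lambda_d$. The operator $X(d,F)$ commutes with $\Stab F$ and with $\Lambda_{c,d}$. By \eqref{eq.ind} and \eqref{eq.magic},
$$\Tr_{L_\mu(\Stab F)}(X(d,F))\leq\Tr_S(e_c)<\infty\;,\qquad\Tr_{L_\om(\Lambda_{c,d})}(X(d,F))\leq\Tr_{L_\om(\Lambda_c)}(e_c)<\infty\;.$$

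{\bf Claim.} If $X(d,F)X(d',F')\neq0$, then $d'$ has a finite $\Lambda_{c,d}$-orbit if and only if $F'$ has a finite $(\Stab F)$-orbit.

Assume that $d'$ has a finite orbit. Then $X(d,F)$ has finite trace over $L_\om(\Lambda_{c,d}\cap\Lambda_{d'})$. The operators $X(d',F'')$, $F''\in\Sigma$, commute with this algebra, add up to $e_c$ and are permuted by $\Stab F$. By Lemma \ref{lem.mass}, $F'$ has a finite orbit. For the converse, apply the same lemma to the algebra $L_\mu(\Stab F\cap\Stab F')$, the family $(X(d'',F'))_{d''\in\cX}$ and the group $\Lambda_{c,d}$.

By our hypothesis on $\Stab i$, the only elements of $\Sigma$ with a finite $(\Stab i)$-orbit are $\emptyset$ and $\{i\}$. Assume that $X(d,i)\neq0$. Then $d\neq c$, so that $X(d,\emptyset)=0$. The claim with $d'=d$ gives
\begin{equation}\label{eq.orth}
X(d,i)X(d,F')=0\quad\text{for all } F'\neq\{i\}.
\end{equation}
By \eqref{eq.magic}, $X(d,i)$ is a projection. This means that $e_c$ and $e(d,i)$ commute, proving the first statement.

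Still assuming that $X(d,i)\neq0$, we show that $c$ and $d$ are the only points of $\cX$ with a finite $\Lambda_{c,d}$-orbit. Let $d'$ be such a point and choose $F'$ with $X(d,i)X(d',F')\neq0$. By the claim, $F'\subset\{i\}$. If $F'=\emptyset$, then $d'=c$. If $F'=\{i\}$, then $d'=d$, because the projections $X(d',i)$, $d'\in\cX$, are orthogonal.

Finally, let $X(d,F)\neq0$. Then $F\neq\emptyset$. Take $j\in F$ and choose $d'$ with $X(d,F)X(d',j)\neq0$. Note that $d'\neq c$. Since $\{j\}$ has a finite $(\Stab F)$-orbit, the claim and the previous paragraph give $d'=d$. By \eqref{eq.orth}, applied to $j$, we get $F=\{j\}$.
\end{proof}

\begin{lemma}\label{lem.square}
Let $i\neq j$ and assume that $x=e_c\,e(c_1,i)\,e(c_2,j)$ is nonzero. Then $x$ is a projection and $x\leq e(c_3,\{i,j\})$ for some $c_3\in\cX$.
\end{lemma}
\begin{proof}
Both $c_1$ and $c_2$ are adjacent to $c$, and $c_1\neq c_2$ by \eqref{eq.magic}. Put $p_l=e_c\,e(c_1,l)$ and $q_l=e_c\,e(c_2,l)$ for $l\in I$. By Lemma \ref{lem.edge}, these are two partitions of $e_c$ into projections. Also $p_lq_l=0$, so that $r_l=p_l+q_l$ is a projection. We have $x=p_iq_j$.

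Choose $c_3$ with $x\,e(c_3,\{i,j\})\neq0$. The projection $e(c_3,\{i,j\})$ commutes with $e(c_1,i)$ and $e(c_2,j)$. It follows that $c_3$ is adjacent to $c_1$ and to $c_2$, and that $e_c\,e(c_3,\{i,j\})\neq0$. In particular, $c_3\neq c$. Define the commuting projections $y_l=\sum_{F\ni l}e(c_3,F)$.

By Lemma \ref{lem.edge}, $e(c_3,F)p_l$ can only be nonzero if $|F\sd\{l\}|=1$. It vanishes for $F=\emptyset$, because $c_3\neq c$. So only two-element sets containing $l$ can occur. The same holds for $q_l$. We conclude that $y_l\geq r_l$, and that $e(c_3,F)e_c=0$ unless $|F|=2$. Therefore,
$$\sum_le_cy_le_c=2e_c=\sum_lr_l\;,$$
which forces $e_cy_le_c=r_l$ for all $l$. Since $r_l$ is a projection, $y_l$ commutes with $e_c$. Hence $r_ir_j=r_jr_i=e(c_3,\{i,j\})e_c$. Expanding the first equality gives
$$p_iq_j+q_ip_j=p_jq_i+q_jp_i\;.$$
Multiplying on the left by $p_i$, we find that $p_iq_j=p_iq_jp_i$. So $p_i$ and $q_j$ commute, and $x\leq r_ir_j\leq e(c_3,\{i,j\})$.
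\end{proof}

\begin{theorem}\label{thm.atoms}
The bimodule $\cH$ is an orthogonal direct sum of finite dimensional subspaces that are permuted by $G\times\Lambda$.
\end{theorem}
\begin{proof}
Let $\cD$ be the von Neumann algebra generated by all $e(c,F)$ with $|F|\leq1$. By Lemmas \ref{lem.edge} and \ref{lem.square}, it is abelian. For fixed $i\neq j$, the projections $x$ of Lemma \ref{lem.square} add up to $1$, and each of them lies under one of the orthogonal projections $e(c_3,\{i,j\})$. So the latter belong to $\cD$. It follows that the $u_{\{i\}}$ normalize $\cD$. Clearly, so do $\cG$ and $\Lambda$.

The projections $z=e_c\prod_{i\in F_0}e(c_i,i)$, with $c,c_i\in\cX$, form a partition of $1$ in $\cD$. Every $k\in\cG\setminus\{e\}$ moves some $i\in F_0$. Then $u_kzu_k^*\leq e(c_i,ki)$ is orthogonal to $z\leq e(c_i,i)$. So $\sum_{k\in\cG}u_kzu_k^*\leq e_c$. By \eqref{eq.ind}, the rank of $z$ is at most $\Tr_S(e_c)<\infty$. Thus $\cD$ is atomic, and the ranges of its minimal projections are the required subspaces.
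\end{proof}

\section{Proof of Theorems \ref{thm.A} and \ref{thm.B}}\label{sec.proofAB}

\begin{proof}[Proof of Theorem \ref{thm.B}]
First let $\cH$ satisfy \eqref{eq.bound}. Let $V$ be one of the subspaces given by Theorem \ref{thm.atoms} and let $D<G\times\Lambda$ be its stabilizer. The orbit of $V$ spans the representation induced from the projective representation $\pi$ of $D$ on $V$. Both $G$ and $\Lambda$ act on $\cH$ by subrepresentations of multiples of their twisted regular representations. So $D\cap G$ and $D\cap\Lambda$ are finite.

Denote by $G_0<G$ and $\Lambda_0<\Lambda$ the projections of $D$. The orbit of $V$ splits into $[\Lambda:\Lambda_0]$ orbits of $G$, and into $[G:G_0]$ orbits of $\Lambda$. By \eqref{eq.ind}, the dimensions of its span over $M$ and over $N$ are
\begin{equation}\label{eq.dim}
\frac{[\Lambda:\Lambda_0]\,\dim V}{|D\cap G|}\qquad\text{and}\qquad\frac{[G:G_0]\,\dim V}{|D\cap\Lambda|}\;.
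\end{equation}
So both indices are finite. The finite group $D\cap G$ is normalized by $G_0$, and is thus trivial because $G$ is icc. Therefore $D$ is the graph of a homomorphism $\delta:\Lambda_0\to G$ with finite kernel and image $G_0$. The $2$-cocycle of $\pi$ is $(\mu\circ\delta)\,\overline\om$, and the orbit of $V$ spans $\cH(\delta,\pi)$.

An arbitrary bifinite bimodule is a direct sum of bimodules satisfying \eqref{eq.bound}, and hence of bimodules $\cH(\delta,\pi)$. By \eqref{eq.dim}, each of these has $M$-dimension at least $1$. So the sum is finite.

Conversely, the restriction of any $\cH(\delta,\pi)$ to $G$, or to $\Lambda$, is a finite sum of representations induced from finite dimensional representations of finite subgroups. So $\cH(\delta,\pi)$ is a bifinite bimodule. This proves conclusion (ii) of Theorem \ref{thm.A}.

To prove conclusion (i), let $\theta:N\to M$ be an isomorphism and consider $\cH=L^2(M)$ with $\xi\cdot x=\xi\theta(x)$. Its $M$-dimension is $1$. By \eqref{eq.dim}, there is a single summand, with $\Lambda_0=\Lambda$ and $V=\C w$ for a unit vector $w\in L^2(M)$. The vectors $u_gw$, $g\in G$, are orthonormal. So $ww^*=1$ and $w$ is a unitary in $M$. The invariance of $V$ under $D$ says that $\theta(v_h)\in\T\,w^*u_{\delta(h)}w$. Since $\theta$ is bijective, so is $\delta$.
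\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
We check the hypotheses of Theorem \ref{thm.B} for the left-right action of $\cG=\Gamma\times\Gamma$ on $I=\Gamma$. This action is transitive. The stabilizer of $e$ acts by conjugation, with infinite orbits on $\Gamma\setminus\{e\}$. If $e\in F\subset\Gamma$, the pointwise stabilizer of $F$ is the diagonal copy of the centralizer $C_\Gamma(F)$. So the required set $F_0$ exists.

If $\Gamma$ has property (T), then (a) holds. Otherwise, take $\cG_1=\Gamma\times\{e\}$ and $\cG_2=\{e\}\times\Gamma$. These groups are nonamenable and act freely, so that they preserve no mean. Let $\kappa$ exceed the bound in \eqref{eq.star} and take a finite set $F$ with $|F|\geq\kappa$. We may assume that $e\in F$. The group $C_\Gamma(F)$ has finite index in $\Stab F$. If $F$ generates a finite group, $C_\Gamma(F)$ is amenable. If $F$ generates an infinite group, $C_\Gamma(F)$ fixes infinitely many points. So (b) holds.
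\end{proof}

\section{Proof of Theorem \ref{thm.C}}

\begin{proof}[Proof of Theorem \ref{thm.C}]
Denote the left-right wreath product by $G$. First assume that $\Gamma$ is nonamenable and has a finite subset with trivial centralizer. An isomorphism $L(\Lambda)\cong L(G)^t$ gives a bifinite bimodule with dimensions $t$ and $1/t$. Since $\Lambda$ is then icc, also the groups $D\cap\Lambda$ in \eqref{eq.dim} are trivial. So both dimensions are integers, $t=1$, and Theorem \ref{thm.A}(i) applies.

If $\Gamma$ is amenable, $L(G)\cong L(S_\infty)$ by \cite{Con76}. The groups are not isomorphic, because $G$ has a nontrivial abelian normal subgroup.

Finally assume that all finite subsets $F\subset\Gamma$ have a nontrivial centralizer. For $x\in L(G)$, let $\operatorname{ht}(x)=\max_g|\tau(xu_g^*)|$ be its height, as in \cite{Ioa10,IPV10}. If $x_n$ are unitaries with $\operatorname{ht}(x_n)\to0$, then $\operatorname{ht}(ax_nb)\to0$ for all $a,b\in L(G)$. So an automorphism $\theta$ of the form in Theorem \ref{thm.A}(i) satisfies $\inf_g\operatorname{ht}(\theta(u_g))>0$. We construct an automorphism for which this infimum is zero.

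Since $\Gamma$ has trivial center, a finite centralizer could be made trivial by enlarging $F$. So all $C_\Gamma(F)$ are infinite. Any finite abelian subgroup $B<C_\Gamma(F)$ can thus be enlarged with an element of $C_\Gamma(F\cup B)$. It follows that $C_\Gamma(F)$ contains $\Z$ or arbitrarily large finite abelian groups. Given $\eps>0$, we find a finitely generated abelian $B<C_\Gamma(F)$ and a unitary $w\in L(B)$ of height at most $\eps$. Indeed, for $B=\Z$ we take the function $\exp(\mathrm{i}r\cos s)$ on the dual circle with $r$ large. For finite $B$, Gauss sums give a unitary whose coefficients all have modulus $|B|^{-1/2}$.

View $w$ in $L(G)$ through the diagonal embedding $\Gamma\to\Gamma\times\Gamma$. Take a finite set $E\subset B$ that carries $w$ up to $\eps$ in $\|\cdot\|_2$. An icc group is not a finite union of centralizers of nontrivial elements, so that some $s\in\Gamma$ commutes with no nontrivial element of $E^{-1}E$. The elements $(k,k)(s,e)(l,l)^{-1}$ with $k,l\in E$ are then distinct. Hence $\operatorname{ht}(wu_{(s,e)}w^*)\leq\eps^2+2\eps$. By taking $F$ large, we can make $w$ commute with any given finite subset of $G$.

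Enumerate $G$. Inductively, we choose such unitaries $w_n$ and elements $g_n\in G$ in such a way that $w_n$ commutes with the first $n$ elements of $G$ and with $w_l$ and $u_{g_l}$ for all $l<n$, and
$$\operatorname{ht}\bigl(\Ad(w_1\cdots w_n)(u_{g_n})\bigr)\leq1/n\;.$$
The automorphisms $\Ad(w_1\cdots w_n)$ and their inverses are eventually constant on every $u_g$. So they converge to an automorphism $\theta$ of $L(G)$, which satisfies $\operatorname{ht}(\theta(u_{g_n}))\leq1/n$.
\end{proof}

\end{document}
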